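\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\pa}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\adj}{\operatorname{adj}}

\begin{document}

\title[The Calder\'on problem for elliptic systems]{The Calder\'on problem for real analytic elliptic systems of arbitrary even order}
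\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove uniqueness in the anisotropic Calder\'on problem for generic real analytic elliptic systems of any size and any even order. Let $P$ be such a system, with real coefficients and a well posed Dirichlet problem, on a compact analytic manifold $M$ of dimension $n\ge3$. Assume that at one point of an open set $\Gamma\subset\pa M$ the complex characteristic hypersurface of $P$ is nonsingular in codimension one. Then the Cauchy data on $\Gamma$ determine the manifold, the vector bundles and all coefficients of $P$, up to a change of the independent variables, of the unknowns and of the equations. The competing system need not be generic. For smooth coefficients we recover the full Taylor series at the boundary. This extends the theorems of Lee--Uhlmann and Lassas--Uhlmann to operators that are not attached to a Riemannian metric.
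\end{abstract}

\maketitle

\section{Introduction}

We study the recovery of an elliptic system from boundary measurements when its leading coefficients are unknown and fully anisotropic. Three tools used for the Laplace--Beltrami operator are missing in this setting. There is no metric, and so there are no boundary normal coordinates. The characteristic roots, and with them the symbol of the Dirichlet-to-Neumann map, cannot be written down. Finally, different modes might be deformed by different diffeomorphisms, and for decoupled systems this does happen. We show that one algebraic condition on the principal symbol, imposed at a single boundary point, gives global uniqueness in the analytic category.

Let $M$ be a compact connected analytic manifold of dimension $n\ge3$ with nonempty boundary and interior $M^\circ$. We regard it as a domain with analytic boundary in an open analytic manifold $\widetilde M$. Let $E$, $F$ be real analytic real vector bundles of rank $N$ over $\widetilde M$. Let $P$ be an elliptic differential operator from $E$ to $F$ of order $m=2r\ge2$ with analytic coefficients. In local coordinates and frames,
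$$
P=p(x,\pa_x)+\text{lower order terms},\qquad D(x,z):=\det p(x,z),\quad z\in\C^n .
$$
The Dirichlet data of a section are its derivatives of order less than $r$ on $\pa M$. Every operator below is assumed to satisfy the following hypothesis.

\medskip
$(H)$: The Dirichlet problem satisfies the Lopatinskii condition, and for each $g\in C^\infty(M,F)$ there is exactly one $u=\cG g\in C^\infty(M,E)$ with $Pu=g$ and zero Dirichlet data.
\medskip

This holds, for instance, if $P$ is strongly elliptic and $0$ is not a Dirichlet eigenvalue. The algebraic condition at a point $x$ is

\medskip
$(S)$: The set $\{z\in\C^n:\ \nabla_zD(x,z)=0\}$ has complex dimension at most $n-3$.
\medskip

For $n=3$ it says that $D(x,\cdot)=0$ is a smooth projective plane curve. Condition $(S)$ is open. It holds for every scalar elliptic operator of order two, and it holds outside a proper algebraic set of symbols for every $n\ge 3$, $m$ and $N$ (Proposition \ref{prop:generic}).

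Let $\Gamma\subset\pa M$ be a nonempty open set. We take it small enough to lie in an analytic chart $(y,s)\in\R^{n-1}\times\R$ in which $M=\{s\ge0\}$ and the bundles are trivial. We identify $\Gamma$ with an open subset of $\R^{n-1}$.

\begin{definition}
A \emph{boundary system} on $\Gamma$ is a family $B=(B_0,\dots,B_{m-1})$,
$$
B_au=\sum_{l\le a}B_{al}(y,\pa_y)\,\pa_s^lu\big|_{s=0},
$$
where $B_{al}$ is a real $N\times N$ differential operator of order at most $a-l$ with analytic coefficients, and the matrices $B_{aa}(y)$ are invertible. Let $\cS(\Gamma)$ be the space of solutions $u\in C^\infty(M,E)$ of $Pu=0$ whose Dirichlet data have compact support in $\Gamma$. The \emph{local Cauchy data} are
$$
\cC=\{Bu:\ u\in\cS(\Gamma)\}\subset C^\infty(\Gamma,\R^{mN}).
$$
\end{definition}

The boundary system is among the unknowns. This matters because the measured flux usually depends on the coefficients.

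\begin{example}
For a second order system
$$
Pu=-\sum_{j,k}\pa_j\bigl(A^{jk}(x)\pa_ku\bigr)+\text{lower order terms},
$$
let $B_0u$ be the trace of $u$ and $B_1u$ its conormal derivative. Then $\cC$ is the graph of the local Dirichlet-to-Neumann map. The conductivity equation, anisotropic elasticity and piezoelectricity are of this form.
\end{example}

Consider now two triples $(M_i,P_i,B^{(i)})$, $i=1,2$, with the same $n,m,N$ and the same $\Gamma\subset\R^{n-1}$.

\begin{definition}
The triples are \emph{equivalent} if there are an analytic diffeomorphism $\Phi:M_1\to M_2$ with $\Phi|_\Gamma=\mathrm{id}$ and analytic bundle isomorphisms $G:\Phi^*E_2\to E_1$, $H:\Phi^*F_2\to F_1$ such that the map $\Theta u=G\,(u\circ\Phi)$ satisfies
\begin{equation}\label{eq:equiv}
P_1\Theta u=H\,(P_2u)\circ\Phi,\qquad B^{(1)}\Theta u=B^{(2)}u,\qquad u\in C^\infty(M_2,E_2).
\end{equation}
\end{definition}

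Equivalent triples have the same local Cauchy data. Our main theorem is the converse.

\begin{theorem}\label{thm:main}
Suppose that $P_1$ satisfies $(S)$ at one point of $\Gamma$. If $\cC_1=\cC_2$, then $(M_1,P_1,B^{(1)})$ and $(M_2,P_2,B^{(2)})$ are equivalent.
\end{theorem}

Nothing is assumed of $P_2$ beyond $(H)$. Neither operator has to be symmetric or close to a given one, and the manifolds and bundles are not known in advance.

The problem goes back to Calder\'on \cite{C}. Kohn and Vogelius \cite{KV} solved it for analytic isotropic conductivities. Lee and Uhlmann \cite{LeU} determined the Taylor series of a Riemannian metric at the boundary, and recovered analytic metrics under topological and convexity assumptions. Lassas and Uhlmann \cite{LaU} removed these assumptions; see also \cite{LTU} and the proof by Poisson embedding in \cite{LLS1}. There are versions of their theorem for the Hodge Laplacian \cite{KLU1}, the conformal Laplacian \cite{LLS2} and connection Laplacians \cite{GK}. In all these cases the principal symbol is a metric times the identity.

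For other principal symbols much less is available. Lower order terms have been recovered when the leading part is known, for example in \cite{I,KLU2}. For static anisotropic elasticity, C\^arstea, Honda and Nakamura \cite{CHN} treated piecewise constant tensors. To our knowledge, the analogue of the Lassas--Uhlmann theorem was not known for general second order systems, or for general scalar operators of order four or higher. Neither was the boundary determination that precedes it.

Our proof never computes the symbol of the boundary map. We write $Pu=0$ as a first order system $\pa_sU=AU$ and call its principal symbol at the boundary $C(\zeta)$. If two systems agree up to a given order, their first discrepancy can be reduced to one polynomial matrix $b(\zeta)$. Equality of the data forces $b$ to preserve the space of decaying modes of $C$. The key point is Proposition \ref{prop:alg}: under $(S)$, every such $b$ has the form $X'\cdot\zeta+X_nC(\zeta)$. This is the symbol of a vector field, so a diffeomorphism removes the discrepancy. By induction we obtain boundary determination for smooth coefficients (Theorem \ref{thm:bd}). The resulting formal diffeomorphism converges because it can be expressed through finitely many Cauchy--Kovalevskaya solutions. Holmgren's theorem then identifies the solutions of the two systems near a point of $\Gamma$.

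Several ingredients are borrowed. Oscillating boundary data were used for boundary determination in \cite{KV}. The duality argument of Lemma \ref{lem:jets} is that of Lax \cite{L} and Malgrange \cite{Ma}. The continuation in Section 4 follows the plan of \cite{LaU,LLS1}, and quotients of solutions serve as coordinates in \cite{LLS2}. Here the unknown factor $G$ could degenerate at the inaccessible boundary, and we need an additional argument to exclude this. Irreducibility of the characteristic variety was exploited in \cite{dH} for a different problem, the recovery of a stiffness tensor from a piece of its slowness surface.

We do not treat symbols that violate $(S)$ on all of $\Gamma$. These include isotropic elasticity and systems of Laplace type with $N>1$. Example \ref{ex:dec} shows that Theorem \ref{thm:main} is false if $(S)$ is simply omitted. For smooth coefficients we prove only boundary determination.

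Section 2 contains the algebra. In Section 3 we determine the Taylor series of $P$, and in Section 4 we prove Theorem \ref{thm:main}. In Section 5 we show that $(S)$ is generic, and that for symmetric systems the map $\Theta$ preserves the energy.

\section{The companion matrix $C(\zeta)$}

For an integer $d$, let $\cM_d$ be the space of block matrices $b=(b_{al})_{0\le a,l<m}$, where $b_{al}(\zeta)$ is an $N\times N$ matrix of real homogeneous polynomials of degree $d+a-l$ in $\zeta\in\C^{n-1}$. Blocks of negative degree are zero. Then $\cM_d\cM_e\subset\cM_{d+e}$. With $\Lambda_t=\operatorname{diag}(I,tI,\dots,t^{m-1}I)$ we have
\begin{equation}\label{eq:hom}
b(t\zeta)=t^d\Lambda_t\,b(\zeta)\,\Lambda_t^{-1},\qquad b\in\cM_d,\quad t\in\C\setminus\{0\}.
\end{equation}
In particular the eigenvalues of $b\in\cM_1$ are $O(|\zeta|)$.

In this section $C\in\cM_1$ is fixed, and we write
$$
z=(\zeta,\lambda),\qquad D(z)=\det(\lambda-C(\zeta)).
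$$
We assume that $D$ satisfies $(S)$ and has no zero in $\R^n\setminus\{0\}$. For real $\xi\ne0$, the roots of the real polynomial $D(\xi,\cdot)$ come in nonreal conjugate pairs. So half of the eigenvalues of $C(i\xi)$ lie in $\re\lambda<0$ and half in $\re\lambda>0$. Let $\Pi^-(\xi)$ and $\Pi^+(\xi)$ be the corresponding spectral projectors.

\begin{proposition}\label{prop:alg}
If $b\in\cM_1$ and $\Pi^+(\xi)\,b(i\xi)\,\Pi^-(\xi)=0$ for all real $\xi\ne0$, then there is a unique $X=(X',X_n)\in\R^n$ such that
$$
b(\zeta)=(X'\cdot\zeta)I+X_nC(\zeta).
$$
\end{proposition}

By $(S)$, the polynomial $D$ has no repeated factor. Let $\Omega\subset\C^{n-1}$ be the complement of the zero set of its discriminant in $\lambda$, and put
$$
Z=\{D=0\}\subset\C^n,\qquad Z_0=\{(\zeta,\lambda)\in Z:\ \zeta\in\Omega\}.
$$
Then $Z_0\to\Omega$ is a covering with $mN$ sheets.

\begin{lemma}\label{lem:lin}
The set $Z_0$ is connected. If $\tau$ is holomorphic on $Z_0$, homogeneous of degree one and $O(|z|)$, then $\tau$ is the restriction of a linear form.
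\end{lemma}

\begin{proof}
The singular set of the hypersurface $Z$ has codimension at least two in $Z$. By Oka's criterion, $Z$ is normal. It is connected because it is a cone. In a connected normal space the complement of a nowhere dense analytic set is connected, and locally bounded holomorphic functions on this complement extend to the whole space; see \cite{GR} for these facts. Thus $Z_0$ is connected, and near $0$ the function $\tau$ is the restriction of a convergent power series. Comparing powers of $t$ in $\tau(tz)=t\tau(z)$, we find that $\tau$ equals the linear term of this series.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:alg}]
For $(\zeta,\lambda)\in Z_0$ let $\Pi_\lambda$ be the rank one spectral projector of $C(\zeta)$. The triples $(\zeta,\lambda,\mu)$ with $(\zeta,\lambda),(\zeta,\mu)\in Z_0$ form a covering of $\Omega$, on which $\Pi_\mu b(\zeta)\Pi_\lambda$ is holomorphic. Draw an arrow $\lambda\to\mu$ between two roots over $\zeta$ if this function is not identically zero on the component containing $(\zeta,\lambda,\mu)$. The directed graph so obtained is locally constant in $\zeta$.

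Let $\Sigma(\zeta,\lambda)$ consist of $\lambda$ and all roots that can be reached from it along arrows. Its cardinality $e$ is locally constant on $Z_0$, hence constant. If $\mu\in\Sigma(\zeta,\lambda)$, then $\Sigma(\zeta,\mu)\subset\Sigma(\zeta,\lambda)$, and so these sets are equal. Thus the sets $\Sigma$ partition the roots. By Lemma \ref{lem:lin},
\begin{equation}\label{eq:trace}
\sum_{\mu\in\Sigma(\zeta,\lambda)}\mu=\alpha\lambda+\ell(\zeta),
\end{equation}
with a constant $\alpha$ and a linear form $\ell$.

Suppose that $e>1$. The left side of \eqref{eq:trace} then takes the same value at two different roots, so $\alpha=0$. Choose a real $\xi$ with $i\xi\in\Omega$. Let $\lambda,\mu$ be roots over $i\xi$ with $\re\lambda<0<\re\mu$. By hypothesis $\Pi_\mu b\,\Pi_\lambda$ vanishes at all nearby points of $i\R^{n-1}$, hence on its whole component. So there is no arrow $\lambda\to\mu$. Therefore each class of the partition lies in one of the two open half planes, and both half planes contain a class. Now \eqref{eq:trace} gives both $\re\ell(i\xi)<0$ and $\re\ell(i\xi)>0$, which is impossible.

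Hence $e=1$, and $b(\zeta)$ is diagonal in an eigenbasis of $C(\zeta)$. Its eigenvalue $\operatorname{tr}(\Pi_\lambda b(\zeta))$ is holomorphic on $Z_0$. By \eqref{eq:hom} and Lemma \ref{lem:lin} it equals $X'\cdot\zeta+X_n\lambda$ for some $X\in\C^n$. This gives the formula for $b$. Since $C$ is not scalar, the real polynomial matrices $\zeta_1I,\dots,\zeta_{n-1}I,C$ are linearly independent. So $X$ is unique, and it is real because $b$ is real.
\end{proof}

\section{Boundary layers, the Taylor series of $P$}

In this section all objects need only be $C^\infty$. We work in the chart $(y,s)$ and multiply each operator on the left by a matrix function, so that the coefficient of $\pa_s^m$ is $I$. After a change of frames independent of $s$, we may also assume that $B^{(1)}_{00}=B^{(2)}_{00}=I$.

Let $\Gamma_0\Subset\Gamma$ be a ball. A \emph{gauge} is a map $\Theta u=G\,(u\circ\Phi)$ defined near $\Gamma_0\times\{0\}$, where $\Phi$ is a diffeomorphism preserving $s\ge0$, and $\Phi=\mathrm{id}$, $G=I$ on $s=0$. It transforms $(P_2,B^{(2)})$ into the pair $(\Theta P_2\Theta^{-1},B^{(2)}\Theta^{-1})$, whose operator we normalize as above. The second member is again a boundary system with $B_{00}=I$.

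\begin{theorem}\label{thm:bd}
Suppose that $\cC_1=\cC_2$ and that $P_1$ satisfies $(S)$ on $\Gamma_0$. Then, after a smooth gauge has been applied to $(P_2,B^{(2)})$, we have $B^{(1)}=B^{(2)}$ on $\Gamma_0$, and the coefficients of $P_1-P_2$ vanish to infinite order on $\Gamma_0\times\{0\}$.
\end{theorem}

We first introduce a filtration. Let $\cD^d$ be the space of block matrices of real differential operators on $\Gamma_0$ whose $(a,l)$ block has order at most $d+a-l$. Blocks of negative order are zero. An element of $\cD^d$ has a principal symbol with values in $\cM_d$, obtained by replacing $\pa_y$ by $\zeta$. The triangular matrix $\mathbf B=(B_{al})$ and its inverse belong to $\cD^0$. For
$$
U=\mathbf B\,(u,\pa_su,\dots,\pa_s^{m-1}u)^t,
$$
the equation $Pu=0$ is equivalent to
\begin{equation}\label{eq:sys}
\pa_sU=A(s)U,\qquad A(s)\in\cD^1,
\end{equation}
where $\mathbf B^{-1}A\mathbf B$ is the companion matrix of $P$. Moreover $U(0)=Bu$, and the top block of $U$ is $u$. The principal symbol $C(y,\zeta)$ of $A(0)$ has characteristic polynomial $D((y,0),(\zeta,\lambda))$.

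Let $\cW^d$ be the space of formal series $L=\sum_{j\ge0}s^jL_j$ with $L_j\in\cD^{d+j}$. The symbol $\sigma_d(L)$ is the series formed by the principal symbols of the $L_j$ in $\cM_{d+j}$. It vanishes exactly when $L\in\cW^{d-1}$. We have $\cW^d\cW^e\subset\cW^{d+e}$ and $\pa_s\cW^d\subset\cW^{d+1}$, and the symbol respects both operations. The Taylor series of $A$ belongs to $\cW^1$, and $\sigma_1(A)=C$.

Let $K$ be the formal solution of $\pa_sK=AK$, $K(0)=I$. Then $K$ and $K^{-1}$ belong to $\cW^0$, and $\sigma_0(K)=e^{sC}$. Denote by $T$ the top block row of $K$. Thus $Tf$ is the formal solution of $Pu=0$, $Bu=f$.

The next lemma is the only place in this section where the data are used. It holds for $(P_2,B^{(2)})$ and for each of its gauge transforms.

\begin{lemma}\label{lem:layer}
Suppose that $\cC_1=\cC_2$. Let $y\in\Gamma_0$, let $\xi\ne0$ be real, and evaluate all symbols at $(y,i\xi)$.

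\textup{(a)} The projectors $\Pi_1^-$ and $\Pi_2^-$ have the same range.

\textup{(b)} Suppose that $A_2-A_1\in\cW^{1-k}$ for some $k\ge1$. Then $C_1=C_2=C$, the symbol $a(s)=\sigma_{1-k}(A_2-A_1)$ is a polynomial in $s$ of degree at most $k$, and
\begin{equation}\label{eq:moment}
\int_0^\infty e^{-sC}\,\Pi^+a(s)\,\Pi^-e^{sC}\,ds=0 .
\end{equation}
\end{lemma}

\begin{proof}
For $L\in\cD^d$, the operator
$$
h^d\,\Lambda_h\,e^{-iy\cdot\xi/h}\,L\,e^{iy\cdot\xi/h}\,\Lambda_h^{-1}
$$
is a polynomial in $h$ whose constant term is the symbol of $L$ at $(y,i\xi)$. Take a column $\phi$ and a row $\psi$ with entries in $C_0^\infty(\Gamma_0)$, and a cutoff $\chi(s)$ of small support which equals $1$ near $0$. We construct
$$
U_h\sim\chi\,e^{iy\cdot\xi/h}\Lambda_h^{-1}\sum_{j\ge0}h^jV_j(y,s/h),\qquad V_0(y,t)=e^{tC_2}\Pi_2^-\phi,
$$
with $(\pa_s-A_2)U_h=O(h^\infty)$ in $C^\infty$ for $s\ge0$. Taylor expansion of $A_2$ leads to equations $(\pa_t-C_2)V_j=R_j$, where $R_j$ is determined by $V_0,\dots,V_{j-1}$. They are solved by
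$$
V_j(y,t)=\int_0^te^{(t-t')C_2}\Pi_2^-R_j(y,t')\,dt'-\int_t^\infty e^{(t-t')C_2}\Pi_2^+R_j(y,t')\,dt'.
$$
All the $V_j$ are supported over $\operatorname{supp}\phi$ and decay exponentially in $t$, together with their derivatives. Borel summation gives $U_h$. In the same way we obtain a row
$$
W_h\sim\chi\,e^{-iy\cdot\xi/h}\sum_{j\ge0}h^jW_j(y,s/h)\,\Lambda_h,\qquad W_0(y,t)=\psi\,\Pi_1^+e^{-tC_1},
$$
which is annihilated by the transpose of $\pa_s-A_1$ modulo $O(h^\infty)$. Hence, for every smooth $U$,
\begin{equation}\label{eq:green}
\int W_h(0)U(0)\,dy+\int_0^\infty\!\!\int W_h(\pa_s-A_1)U\,dy\,ds=O(h^\infty)\sup|U|,
\end{equation}
where the supremum is over a fixed compact set.

Let $u_h$ be the top block of $U_h$, with the gauge undone and extended by zero to $M_2$. Then $P_2u_h=O(h^\infty)$. The operators $\cG_i$ are continuous on $C^\infty$ by the open mapping theorem. Thus $u_h-\cG_2P_2u_h$ lies in the complexification of $\cS_2(\Gamma)$, and its Cauchy data on $\Gamma_0$ are $f_h=U_h(0)+O(h^\infty)$. Since $\cC_1=\cC_2$, there is a solution of $P_1u=0$ with the same Cauchy data. Its Dirichlet data are supported in a fixed compact subset of $\Gamma$, and each of their $C^l$ norms is bounded by a power of $1/h$. By continuity of $\cG_1$, the solution has such bounds too. Apply \eqref{eq:green} first to the corresponding solution of \eqref{eq:sys}, and then to $U_h$. This gives
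\begin{equation}\label{eq:two}
\int W_h(0)U_h(0)\,dy=O(h^\infty),\qquad \int_0^\infty\!\!\int W_h(A_2-A_1)U_h\,dy\,ds=O(h^\infty).
\end{equation}
The first integral tends to $\int\psi\,\Pi_1^+\Pi_2^-\phi\,dy$. So $\Pi_1^+\Pi_2^-=0$, and (a) follows because both ranges have dimension $mN/2$.

In case (b) the difference $A_2-A_1$ lies in $\cW^0$, so $C_1=C_2$. Write
$$
A_2-A_1=\sum_{j=0}^ks^jL_j+s^{k+1}L(s),\qquad L_j\in\cD^{1-k+j},\quad L(s)\in\cD^1 .
$$
The last term does not contribute to $a(s)$. After the substitution $s=ht$, the second integral in \eqref{eq:two} becomes
$$
h^k\int_0^\infty\!\!\int\psi\,e^{-tC}\Pi^+a(t)\,\Pi^-e^{tC}\phi\,dy\,dt+O(h^{k+1}).
$$
Since $\phi$ and $\psi$ are arbitrary, \eqref{eq:moment} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bd}]
We keep $(P_1,B^{(1)})$ fixed and show that successive gauges achieve
\begin{equation}\label{eq:Ik}
T_2-T_1\in\cW^{-k},\qquad k=1,2,\dots .
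\end{equation}
Here a row is regarded as the top row of a block matrix. A gauge $\Theta$ replaces $T_2$ by $\Theta T_2$, which is computed by Taylor's formula.

\emph{The case $k=1$.} By Lemma \ref{lem:layer}(a), $C_2$ preserves the range of $\Pi_1^-$. Proposition \ref{prop:alg} gives $C_2=X'\cdot\zeta+X_nC_1$. The real vector $X(y)$ is smooth, being the solution of an injective linear system with smooth coefficients. On the range of $\Pi_1^-$ both $C_1(i\xi)$ and $C_2(i\xi)$ have their spectrum in $\re\lambda<0$, so $X_n>0$. Apply the gauge
$$
G=I,\qquad \Phi(y,s)=\bigl(y-sX'/X_n,\ s/X_n\bigr).
$$
The new symbol $\sigma_0(T_2)$ is the top row of $e^{-sX'\cdot\zeta/X_n}e^{sC_2/X_n}=e^{sC_1}$. This is \eqref{eq:Ik} for $k=1$.

\emph{From $k$ to $k+1$.} Assume \eqref{eq:Ik}. Let $J_i=\mathbf B_i^{-1}K_i$. Its block rows are $\pa_s^aT_i$, $0\le a<m$, so $J_2-J_1\in\cW^{-k}$. Since $\mathbf B_i=J_i(0)^{-1}$, $K_i=\mathbf B_iJ_i$ and $A_i=(\pa_sK_i)K_i^{-1}$, we obtain
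\begin{equation}\label{eq:diff}
\mathbf B_2-\mathbf B_1\in\cD^{-k},\qquad K_2-K_1\in\cW^{-k},\qquad A_2-A_1\in\cW^{1-k}.
\end{equation}
Write $a(s)=\sum_{j=0}^ks^ja_j$, where $a_j$ takes values in $\cM_{1-k+j}$. Define $q(s)=\sum_{j=0}^ks^jq_j$ and $b$ by
$$
q_0=0,\qquad (j+1)q_{j+1}=a_j+[C,q_j]\quad(0\le j<k),\qquad b=a_k+[C,q_k].
$$
Then $q_j$ takes values in $\cM_{j-k}$, $b$ takes values in $\cM_1$, and
\begin{equation}\label{eq:normal}
a=\pa_sq-[C,q]+s^kb .
\end{equation}
We have $e^{-sC}(\pa_sq-[C,q])e^{sC}=\pa_s(e^{-sC}qe^{sC})$ and $q(0)=0$. So the first two terms of \eqref{eq:normal} contribute nothing to \eqref{eq:moment}. On matrices of the form $\Pi^+Y\Pi^-$, the operator $\operatorname{ad}C=[C,\cdot\,]$ has its spectrum in the open right half plane. Hence \eqref{eq:moment} reads
$$
k!\,(\operatorname{ad}C)^{-k-1}\bigl(\Pi^+b\,\Pi^-\bigr)=0 .
$$
By Proposition \ref{prop:alg}, $b=X'\cdot\zeta+X_nC$ with a smooth real $X(y)$.

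The symbol $\delta=\sigma_{-k}(K_2-K_1)$ solves $\pa_s\delta=C\delta+ae^{sC}$, $\delta(0)=0$. Since $b$ commutes with $C$, \eqref{eq:normal} gives
$$
\delta=\Bigl(q(s)+\frac{s^{k+1}}{k+1}\,b\Bigr)e^{sC}.
$$
The $(0,l)$ block of $q_j$ has degree $j-k-l$. Thus the top row of $q(s)$ is $(s^kg(y),0,\dots,0)$, with a real matrix $g(y)$. Consequently
$$
\sigma_{-k}(T_2-T_1)=\Bigl(s^kg+\frac{s^{k+1}}{k+1}\,(X'\cdot\zeta+X_n\pa_s)\Bigr)\sigma_0(T_1).
$$
Apply the gauge
$$
G=I-s^kg(y),\qquad \Phi(y,s)=(y,s)-\frac{s^{k+1}}{k+1}\,X(y).
$$
By Taylor's formula it changes $T_2$ by an element of $\cW^{-k}$ with exactly the opposite symbol. The remaining Taylor terms lie in $\cW^{-2k}\subset\cW^{-k-1}$. This proves \eqref{eq:Ik} with $k+1$ in place of $k$.

\emph{Conclusion.} The gauge used in the passage from $k$ to $k+1$ is the identity modulo $O(s^k)$. So the Taylor series of the composite gauges stabilize, and Borel's lemma gives a smooth gauge with the limiting series. Relation \eqref{eq:Ik} implies $T_2-T_1=O(s^k)$, because operators of negative order are zero. After the limiting gauge, therefore, $T_2=T_1$. Now \eqref{eq:diff} holds for every $k$. Hence $\mathbf B_1=\mathbf B_2$, and $A_1$, $A_2$ have the same Taylor series. The same is then true of $P_1$ and $P_2$.
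\end{proof}

\section{The diffeomorphism $\Phi$}

We return to analytic coefficients. Distribution solutions of an analytic elliptic system are analytic. Under $(H)$, smooth solutions are also analytic up to any open part of the boundary on which their Dirichlet data vanish; see \cite{MN} and \cite[Chapter 6]{Mo}. We first describe the jets of the solutions that can be produced from a boundary patch.

\begin{lemma}\label{lem:jets}
Let $\Gamma'\subset\Gamma$ be open and nonempty, and let $u$ range over $\cS(\Gamma')$.

\textup{(a)} The jets of $u$ of order $m-1$ at finitely many distinct points of $M^\circ\cup\Gamma'$ can be prescribed arbitrarily.

\textup{(b)} A linear functional of the $m$-jet at $x\in M^\circ$ which vanishes on $\cS(\Gamma')$ is a linear functional of $Pu(x)$.

\textup{(c)} Let $x\in\pa M\setminus\overline{\Gamma'}$, and write $u=s^r\tilde u$ in a boundary chart at $x$. The value and the first tangential derivatives of $\tilde u$ at $x$ can be prescribed arbitrarily.
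\end{lemma}

\begin{proof}
Let $\nu$ be a linear functional of the jets in question that vanishes on $\cS(\Gamma')$. Let $Y$ be the finite set of points involved. The formula $w(g)=\nu(\cG(g|_M))$ defines a distribution on $\widetilde M$ supported in $M$. If the Dirichlet data of a smooth section $\phi$ have compact support in $\Gamma'$, then $\phi-\cG P\phi\in\cS(\Gamma')$, and so
\begin{equation}\label{eq:dual}
w(P\phi)=\nu(\phi).
\end{equation}
Thus $P^tw=\nu$ in the complement of $\pa M\setminus\Gamma'$, and there $w$ is analytic off $Y$. It vanishes outside $M$. By continuation through $\Gamma'$ it vanishes on the connected set $M^\circ\setminus Y$.

Near a boundary point we can therefore write $w=\sum_{l\le L}w_l(y)\otimes\delta^{(l)}(s)$. Insert $\phi=s^{m+L}\psi$ in \eqref{eq:dual}, with $\psi$ supported near that point. Then $\nu(\phi)=0$, since at boundary points $\nu$ involves fewer than $m$ normal derivatives. The coefficient of $\pa_s^m$ in $P$ is invertible, so $w_L=0$. Hence $w$ is supported in $Y\cap M^\circ$.

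If $w$ is nonzero and of order $L$ at an interior point, then by ellipticity $P^tw$ has order exactly $m+L$ there. This proves (b). In cases (a) and (c) it gives $w=0$. Then \eqref{eq:dual} shows that $\nu=0$; in case (c) one takes $\phi=s^r\psi$.
\end{proof}

From now on we assume the hypotheses of Theorem \ref{thm:main}. For $f\in\cC_1=\cC_2$ let $u_i^f\in\cS_i(\Gamma)$ be the solution with $B^{(i)}u_i^f=f$. It is unique by $(H)$. The Dirichlet data of $u_1^f$ and $u_2^f$ have the same support, namely that of the first $r$ blocks of $f$.

Let $O$ be the open set of points of $M_1^\circ$ near which there are an analytic local diffeomorphism $\Phi$ into $M_2^\circ$ and an analytic isomorphism $G$ such that
\begin{equation}\label{eq:match}
u_1^f=G\,(u_2^f\circ\Phi)\qquad\text{for all } f.
\end{equation}
By Lemma \ref{lem:jets}(a), this relation determines $\Phi(x)$ and $G(x)$. So both are globally defined on $O$. The same lemma, applied to $P_1$, shows that $\Phi$ is injective.

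\begin{proposition}\label{prop:local}
The set $O$ is not empty.
\end{proposition}

\begin{proof}
Let $(S)$ hold at $x_0\in\Gamma$, and hence on a ball $\Gamma_0$ about $x_0$. Let $(\Phi_0,G_0)$ be the smooth gauge of Theorem \ref{thm:bd}. We write $\equiv$ for equality to infinite order on $s=0$. For Cauchy data $f$ analytic near $x_0$, the Cauchy--Kovalevskaya theorem gives local analytic solutions $w_i^f$ of $P_iw=0$, $B^{(i)}w=f$. Formal solutions are unique, so
$$
w_1^f\equiv G_0\,(w_2^f\circ\Phi_0).
$$
Choose $N$ such data whose top blocks are the standard basis vectors. The corresponding solutions are the columns of analytic matrices $Q_i$ that are invertible near $x_0$. The quotients $v_i^f=Q_i^{-1}w_i^f$ satisfy $v_1^f\equiv v_2^f\circ\Phi_0$. Since $m\ge2$, we can choose $n$ further data such that the first components of the $v_2^f$ form a coordinate system $\kappa_2$ at $x_0$. Define $\kappa_1$ from the $v_1^f$ in the same way. Then
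$$
\Phi=\kappa_2^{-1}\circ\kappa_1\equiv\Phi_0,\qquad G=Q_1\,(Q_2\circ\Phi)^{-1}\equiv G_0 .
$$
This is an analytic gauge $\Theta$ with the same Taylor series as the smooth one. By Theorem \ref{thm:bd} and analyticity, it transforms $(P_2,B^{(2)})$ into $(P_1,B^{(1)})$ near $x_0$.

For $f\in\cC_1$, the functions $u_1^f$ and $\Theta u_2^f$ now solve $P_1u=0$ in a fixed half ball about $x_0$ and have the same Cauchy data. By Holmgren's theorem and interior analyticity they coincide in this half ball.
\end{proof}

We need two consequences of \eqref{eq:match}. First, by Lemma \ref{lem:jets}(b) there is a bundle map $H$ such that
\begin{equation}\label{eq:inter}
P_1\bigl(G\,(u\circ\Phi)\bigr)=H\,(P_2u)\circ\Phi,\qquad p_1(x,d\Phi^t\eta)\,G=H\,p_2(\Phi(x),\eta).
\end{equation}
The second formula shows that $H$ is analytic and invertible. Taking determinants,
\begin{equation}\label{eq:det}
D_1(x,d\Phi^t\eta)=c(x)\,D_2(\Phi(x),\eta),\qquad c(x)\ne0 .
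\end{equation}
Second, fix smooth metrics on the manifolds and the bundles. By ellipticity and compactness, $|D_i(x,\eta)|$ is comparable to $|\eta|^{mN}$ for real $\eta$. Therefore
\begin{equation}\label{eq:qc}
\|d\Phi\|\,\|d\Phi^{-1}\|\le C_0,
\end{equation}
where $C_0$ depends only on $P_1$, $P_2$ and the metrics. Both consequences hold as soon as \eqref{eq:match} is known for the solutions in $\cS_i(\Gamma')$, for some nonempty open $\Gamma'\subset\Gamma$.

\begin{proposition}\label{prop:int}
We have $O=M_1^\circ$, and $\Phi$ is a diffeomorphism onto $M_2^\circ$.
\end{proposition}

\begin{proof}
Let $x_k\in O$ converge to $x\in M_1^\circ$. Passing to a subsequence, assume that $\Phi(x_k)\to x'\in M_2$. We prove that $x\in O$. We shall choose tuples of data for which two determinants, one at $x$ and one at $x'$, are nonzero. This can be done simultaneously whenever it can be done separately, since both determinants are polynomials on the line joining two tuples.

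\emph{Case 1: $x'\in M_2^\circ$.} By Lemma \ref{lem:jets}(a), choose $N$ data whose solutions form matrices $Q_1$, $Q_2$ invertible at $x$, $x'$ respectively. Put $v_i^f=Q_i^{-1}u_i^f$. For large $k$ we have $v_1^f=v_2^f\circ\Phi$ near $x_k$. Choose $n$ data such that the first components of the $v_i^f$ form coordinate systems $\kappa_1$ at $x$ and $\kappa_2$ at $x'$. The map $\widehat\Phi=\kappa_2^{-1}\circ\kappa_1$ is an analytic diffeomorphism of a ball about $x$, and it agrees with $\Phi$ near $x_k$. By analyticity $v_1^f=v_2^f\circ\widehat\Phi$ in this ball for all $f$. So $x\in O$, with $G=Q_1(Q_2\circ\widehat\Phi)^{-1}$.

\emph{Case 2: $x'\in\pa M_2$.} We show that this is impossible. Choose a nonempty open $\Gamma'\Subset\Gamma$ with $x'\notin\overline{\Gamma'}$, and use only solutions in $\cS_i(\Gamma')$. By Lemma \ref{lem:jets}(a) and (c), we can take $Q_1$ invertible at $x$ and $Q_2=s^r\widetilde Q_2$ with $\widetilde Q_2$ invertible at $x'$. The quotients $v_2^f$ are then smooth in a closed half ball $V$ about $x'$ and analytic in its interior. Choose coordinates $\kappa_1$ at $x$ as before, and let $\kappa_2$ be the corresponding functions on $V$. If $V$ is small, $\Psi=\kappa_1^{-1}\circ\kappa_2$ is defined on $V$, and $\Psi(x')=x$. Near $\Phi(x_k)$ it is the inverse of $\Phi$. Hence
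\begin{equation}\label{eq:psi}
v_2^f=v_1^f\circ\Psi\quad\text{on } V,
\end{equation}
and $d\Psi$ is invertible on a dense open subset of $V$. There \eqref{eq:qc} applies to the local inverses of $\Psi$. By continuity, $d\Psi(x')$ is either zero or invertible. It is not zero, because by Lemma \ref{lem:jets}(c) some $v_2^f$ has a nonzero tangential derivative at $x'$.

Thus $d\Psi(x')$ is invertible. Since $r\le m-1$, \eqref{eq:psi} and Lemma \ref{lem:jets}(a) at $x$ show that the $r$-jet of $v_2^f$ at $x'$ is arbitrary. But the equation
$$
P_2\bigl(s^r\widetilde Q_2\,v_2^f\bigr)(x')=0
$$
is a linear relation on this $r$-jet, in which $\pa_s^rv_2^f$ has an invertible coefficient. This is a contradiction.

So $O$ is closed in $M_1^\circ$, and Proposition \ref{prop:local} gives $O=M_1^\circ$. The proof of closedness did not use $(S)$. Exchanging the two triples, we obtain $\Phi(O)=M_2^\circ$.
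\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It remains to extend $\Phi$, $G$, $H$ to the boundary and to identify them on $\Gamma$. Let $x\in\pa M_1$. Take interior points $x_k\to x$ with $\Phi(x_k)\to x'$. By Proposition \ref{prop:int}, $x'\in\pa M_2$. Choose $\Gamma'\Subset\Gamma$ whose closure avoids both $x$ and $x'$. By Lemma \ref{lem:jets}(c) there are corresponding matrices of solutions $Q_i=s^r\widetilde Q_i$, with $\widetilde Q_i$ invertible at $x$ and $x'$ respectively. The quotients $v_i^f$ are analytic up to the boundary. By the same lemma we can choose $n-1$ data such that the first components of the $v_i^f$ restrict to coordinates on $\pa M_i$ at these points. Use these functions as the variables $y$, together with $s$, on half balls $V_1\ni x$ and $V_2\ni x'$. Then
$$
\Phi(y,s)=(y,\varphi(y,s))\qquad\text{on } V_1\cap\Phi^{-1}(V_2).
$$
Since $d\Phi^t$ fixes the covectors $(\eta',0)$, \eqref{eq:qc} bounds both $d\Phi$ and $d\Phi^{-1}$ on this set. Following segments that start at $x_k$, we see that $\Phi$ maps a small open half ball about $x$ into $V_2$ and is Lipschitz there. Moreover $\varphi\to0$ as $s\to0$, the gradient $\gamma=\nabla\varphi$ is bounded, and $|\gamma_n|$ is bounded below.

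At a point $w$ of this half ball, \eqref{eq:det} becomes
\begin{equation}\label{eq:grad}
D_1\bigl(w,(\eta',0)+\eta_n\gamma\bigr)=\frac{D_1(w,e_1)}{D_2(\Phi(w),e_1)}\,D_2(\Phi(w),\eta),\qquad e_1=(1,0,\dots,0).
\end{equation}
The left side is a polynomial in $\eta$, and as a function of $\gamma$ it is an immersion on $\{\gamma_n\ne0\}$. Indeed, its derivative in a real direction $\dot\gamma$ vanishes only if $\dot\gamma\cdot\nabla_zD_1\equiv0$. This forces $D_1(w,\dot\gamma)=0$, and so $\dot\gamma=0$. The cluster set of $\gamma$ at $x$ is connected and lies in a discrete fibre of this immersion, so it is a single point. The implicit function theorem, applied to $n$ of the coefficients in \eqref{eq:grad}, now gives
$$
\nabla\varphi(w)=\Xi(w,\varphi(w))
$$
near $x$, with $\Xi$ analytic near $(x,0)$. In particular $\varphi$ solves an analytic ordinary differential equation in $s$, with analytic initial values on a slice $s=\varepsilon>0$. Hence $\varphi$ extends analytically across $s=0$, where $\varphi=0$ and $\pa_s\varphi\ne0$. It follows that
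$$
G=(s/\varphi)^r\,\widetilde Q_1\,(\widetilde Q_2\circ\Phi)^{-1}
$$
is analytic and invertible up to the boundary. By \eqref{eq:inter}, so is $H$. The same argument applies to $\Phi^{-1}$. Thus $\Phi:M_1\to M_2$ is an analytic diffeomorphism, and the first identity in \eqref{eq:equiv} holds.

Finally let $x\in\Gamma$. The equality $B_0^{(2)}u_2^f=B_0^{(1)}u_1^f$ and \eqref{eq:match} express $u_2^f(x)$ linearly in terms of $u_2^f(\Phi(x))$. By Lemma \ref{lem:jets}(a) this is impossible if $\Phi(x)$ is another point of $\Gamma$. It is also impossible if $\Phi(x)\in\pa M_2\setminus\Gamma$, where all the $u_2^f$ vanish. So $\Phi(x)=x$. The functional $u\mapsto(B^{(1)}\Theta u-B^{(2)}u)(x)$ has order less than $m$ and vanishes on $\cS_2(\Gamma)$. By Lemma \ref{lem:jets}(a) it is zero. This is the second identity in \eqref{eq:equiv}.
\end{proof}

\section{Generic and symmetric systems}

We first check that $(S)$ is generic, also within the usual structured classes of symbols.

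\begin{proposition}\label{prop:generic}
Let $\mathcal V$ be the space of all complex $N\times N$ matrices, or of all symmetric ones. Let $\mathcal P$ be a vector space of real $\mathcal V$-valued symbols, homogeneous of degree $m$ in $n\ge3$ variables. Suppose that evaluation at $z$ maps $\mathcal P\otimes\C$ onto $\mathcal V$ for every $z\in\C^n\setminus\{0\}$. Then $(S)$ holds outside a proper algebraic subset of $\mathcal P$.
\end{proposition}

\begin{proof}
Condition $(S)$ is Zariski open, by upper semicontinuity of the dimension of the projective variety $\{\nabla D=0\}$. Real points are Zariski dense in $\mathcal P\otimes\C$, so it suffices to find one complex symbol satisfying $(S)$. The map $(p,z)\mapsto p(z)$ is a submersion for $z\ne0$. By Sard's theorem some $p:\C^n\setminus\{0\}\to\mathcal V$ is transversal to all the strata of constant rank. If $\nabla D(z)=0$, then $D(z)=0$ by Euler's identity. The determinant has nonzero differential on the stratum of corank one, so by transversality $p(z)$ has corank at least two. These strata have codimension at least three in $\mathcal V$, and so do their preimages.
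\end{proof}

\begin{example}
The proposition applies to the space of all symbols and to the space of all symmetric symbols. It also applies to the symbols $L(z)^t\,\mathsf C\,L(z)$, where $\mathsf C$ ranges over the symmetric matrices and $L$ is a fixed real symbol of degree $r$ that is injective for all complex $z\ne0$. The choice $Lu=\nabla u+\nabla u^t$ gives anisotropic elasticity. Adjoining the gradient of a scalar potential gives piezoelectricity. Taking the gradient of the strain gives the leading part of strain gradient elasticity.
\end{example}

For variational systems the factor $H$ is determined by $\Phi$ and $G$. Let $m=2$, and let $\mathfrak a_i(u,v)$ be the integral over $M_i$ of an analytic density that is a symmetric bilinear form in the first jets of $u$ and $v$. Define $P_i$, with values in $E_i^*$ tensored with densities, and the conormal derivative $B_1^{(i)}$ by
\begin{equation}\label{eq:form}
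\mathfrak a_i(u,v)=\int_{M_i}\langle P_iu,v\rangle+\int_\Gamma B_1^{(i)}u\cdot B^{(i)}_0v\,dy .
\end{equation}
Here $B_0^{(i)}$ is the trace, and the trace of $v$ has compact support in $\Gamma$.

\begin{corollary}\label{cor:sym}
In this situation, suppose that $(H)$ holds for both operators, that $P_1$ satisfies $(S)$ at a point of $\Gamma$, and that the local Dirichlet-to-Neumann maps agree. Then the map $\Theta$ of Theorem \ref{thm:main} satisfies $\mathfrak a_1(\Theta u,\Theta v)=\mathfrak a_2(u,v)$ for all $u$ and all $v$ as in \eqref{eq:form}.
\end{corollary}

\begin{proof}
Transport $\mathfrak a_2$ to $M_1$ by $\Theta$. The two boundary systems then agree, and $P_1=HP_2$ with both operators formally symmetric. In particular $Hp_2=p_2H^t$. At a point where $(S)$ holds, $H^t$ therefore preserves the line $\ker p_2(z)$ for every $z$ with $D_2(z)=0$, $\nabla D_2(z)\ne0$. These $z$ form a connected set, as in Lemma \ref{lem:lin}. So the eigenvalue $c$ of $H^t$ on this line does not depend on $z$. The polynomial matrix $(H^t-c)\adj p_2(z)$ vanishes on $\{D_2=0\}$ and is thus divisible by $D_2$. Its degree is less than that of $D_2$, so it is zero, and $H=cI$.

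This holds on an open set, so by analyticity $H=c(x)I$ everywhere. Symmetry gives $cP_2=P_2c$. The principal symbol of this commutator is $\nabla c\cdot\nabla_zp_2$, so $c$ is constant by ellipticity. By \eqref{eq:form}, the expression $\int\langle P_iu,v\rangle-\int\langle P_iv,u\rangle$ equals the same nonzero boundary form for $i=1,2$. Hence $c=1$, and \eqref{eq:form} gives the assertion.
\end{proof}

\begin{remark}
For two Laplace--Beltrami operators, $G=\Theta1$ is harmonic and has the same Cauchy data on $\Gamma$ as the constant $1$. So $G=1$. Since $n\ge3$, Corollary \ref{cor:sym} then says that $\Phi$ is an isometry, which is the theorem of \cite{LaU}.
\end{remark}

\begin{example}\label{ex:dec}
Condition $(S)$ cannot be omitted. Let $M$ be the closed unit ball with the Euclidean metric $g$, and let $\psi(x)=x+\varepsilon(1-|x|^2)e_1$ with $\varepsilon\ne0$ small. This is an analytic diffeomorphism of $M$ which fixes the boundary and is not conformal. The systems
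$$
P_1=\Delta_g\oplus\Delta_g,\qquad P_2=\Delta_g\oplus\Delta_{\psi^*g}
$$
have the same Dirichlet-to-Neumann map. The characteristic polynomial of $P_1$ is a square at every point, and that of $P_2$ is not. By \eqref{eq:det} they are not equivalent. In this example each mode is moved by its own diffeomorphism, which is the possibility that Proposition \ref{prop:alg} excludes.
\end{example}

\end{document}
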